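\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\NQ}{\mathit{NQ}}
\newcommand{\ndeg}{\mathit{ndeg}}
\newcommand{\tr}{^{\mathsf T}}

\title{The Exact Quantum Query Complexity\\ of Almost All Boolean Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study exact quantum algorithms for typical Boolean functions~$f$. Such algorithms output $f(x)$ with certainty on every input~$x$. Almost all functions of $n$ bits need $n$ classical queries, and about $n/2$ quantum queries if errors are allowed, but their exact quantum query complexity was only known to lie between $n/2$ and $n-1$. We show that it is $n/2+O(n^{0.99})$. Hence, for almost all functions, the exact, bounded-error, and nondeterministic quantum query complexities are asymptotically equal. The proof steers the amplitudes of the algorithm into the span of the low-degree nondeterministic polynomials of $f$ and of its complement.
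\end{abstract}

\section{Introduction}

\subsection{Motivation}

The best-known quantum speed-ups concern functions with a lot of structure. A complementary question is how much a quantum computer helps for a function with no structure at all. We say that \emph{almost all} functions have some property if a uniformly random $f:\{0,1\}^n\to\{0,1\}$ has it with probability $1-o(1)$.

Let $D(f)$, $Q_E(f)$, and $Q_2(f)$ be the deterministic, exact quantum, and bounded-error quantum query complexities of~$f$. Almost all functions have $D(f)=n$. The bounded-error case is also understood. Van Dam~\cite{vandam} showed that $n/2+O(\sqrt n)$ queries suffice to learn the whole input with high probability. Ambainis~\cite{amb99} proved a lower bound of about $n/4$ for almost all functions, and Ambainis, Ba\v{c}kurs, Smotrovs, and de Wolf~\cite{absw} improved this to $n/2-o(n)$.

The exact case has remained open. Van Dam's algorithm cannot be made exact, because it computes AND along with everything else, and $Q_E(\mathrm{AND})=n$. For almost all~$f$, the known bounds are
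\[
\frac n2\le Q_E(f)\le n-1 .
\]
The first inequality follows from the polynomial method of Beals et al.~\cite{bbcmw}. The second is due to Ambainis, Gruska, and Zheng~\cite{agz}. Much larger exact speed-ups are known for specially chosen functions~\cite{amb16,mjm}; see~\cite{ambicm} for a survey. For almost all functions, however, we are not aware of any earlier upper bound $cn$ with $c<1$. We show that the lower bound is the truth.

\begin{theorem}\label{main}
Almost all $f:\{0,1\}^n\to\{0,1\}$ satisfy $n/2\le Q_E(f)\le n/2+O(n^{0.99})$.
\end{theorem}

We have not optimized the exponent $0.99$. Only queries are counted, and the algorithm depends on the whole truth table of~$f$.

\subsection{From nondeterministic to exact algorithms}

Our starting point is de Wolf's characterization of nondeterministic quantum query complexity~\cite{wolf}. A \emph{nondeterministic polynomial} for $f$ is one whose support on $\{0,1\}^n$ is $f^{-1}(1)$. He proved that the least degree $\ndeg(f)$ of such a polynomial equals $\NQ(f)$, the number of queries needed to accept precisely the $1$-inputs with positive probability. The lower bound looks at the \emph{linear span of the amplitudes} rather than at the acceptance probability, and thereby avoids losing a factor of~2. The upper bound builds a polynomial from its Fourier expansion by querying parities in superposition.

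We apply this point of view at every step of an exact algorithm. Suppose such an algorithm makes $T$ queries, and let $p$ be in the span of its amplitudes after $t$ of them. Then
\begin{equation}\label{twodeg}
\deg(p)\le t\qquad\text{and}\qquad \deg\bigl((-1)^fp\bigr)\le 2T-t .
\end{equation}
For the second inequality, finish the computation, apply the phase $(-1)^{f(x)}$, and undo the last $T-t$ queries. At $t=T$, condition~\eqref{twodeg} says that $p$ is the sum of two polynomials of degree $\le T$, one supported on $f^{-1}(1)$ and one on $f^{-1}(0)$. A generic linear combination of the former, as in~\cite{wolf}, is a nondeterministic polynomial for~$f$. Condition~\eqref{twodeg} also shows that, for $T\approx n/2$, it is too late to fix the errors at the end: the algorithm has to depend on $f$ almost from the start.

For random $f$, the second condition in~\eqref{twodeg} removes only a tiny fraction of the dimensions allowed by the first. We therefore run van Dam's algorithm, and at regular checkpoints we cut out the forbidden directions. Section~\ref{secapprox} shows that the pieces that are cut out can be rerouted, so that everything fits together up to a very small error. Section~\ref{secexact} removes this error. It is carried along separately, using few extra queries, and is canceled by the last query.

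Besides~\cite{wolf,vandam}, we use the description of algorithms by Gram matrices due to Barnum, Saks, and Szegedy~\cite{bss}, Anderson's shorted operators~\cite{anderson}, and a noncommutative Khintchine inequality~\cite{hp,rauhut}. Lemma~\ref{belt}, in which part of the state is borrowed and returned, is similar in spirit to the catalysts of Belovs and Yolcu~\cite{by}.

\section{Queries and polynomials}

\subsection{Functions and polynomials}

Let $N=2^n$ and $\chi_U(x)=(-1)^{\sum_{i\in U}x_i}$ for $U\subseteq[n]$. We identify a vector $v\in\mathbb R^N$, indexed by sets, with the polynomial $\sum_Uv(U)\chi_U$. We write $\oplus$ for symmetric difference, $B\oplus K=\{S\oplus K: S\in B\}$ for a family~$B$, and
\[
\delta(S)=\bigl||S|-n/2\bigr| .
\]
The \emph{level} of a set is its size. The operator norm is $\|\cdot\|$, and $\preceq$ is the positive semidefinite order.

Multiplication by $\chi_K$ is the permutation matrix $Z_K:e_U\mapsto e_{U\oplus K}$. Multiplication by $(-1)^f$ is a symmetric orthogonal matrix $F$ that commutes with every~$Z_K$. Put $g_S=\sqrt N\,Fe_S$ and $G_S=\diag(g_S)$, and let $C_B$ be the matrix with columns $g_S$, $S\in B$. Then
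\[
Z_Kg_S=g_{S\oplus K},\qquad Z_KG_SZ_K=G_{S\oplus K},\qquad G_Sa=\diag(a)g_S .
\]
For families $A$ and $B$, define
\[
\V(A,B)=\{v : v\text{ is supported on }A\text{, and }g_S\tr v=0\text{ for all }S\in B\}.
\]
These are the polynomials $p$ with spectrum in $A$ for which $(-1)^fp$ has no Fourier coefficient in~$B$. We have $Z_K\V(A,B)=\V(A\oplus K,B\oplus K)$. A symmetric matrix \emph{lives on} a subspace if its range is contained in it.

Let $q$ be a probability distribution with support $A$, and let $D=\diag(q)$. For a symmetric matrix $E$ supported on $A\times A$, put $\|E\|_q=\|D^{-1/2}ED^{-1/2}\|$. Let $\Pi$ be the orthogonal projector onto $D^{-1/2}\V(A,B)$, and define the shorted operator
\[
\Gamma(q,B)=D^{1/2}\,\Pi\,D^{1/2}.
\]
It lives on $\V(A,B)$. Conjugating by $D^{-1/2}$ shows that
\begin{equation}\label{order}
E\text{ lives on }\V(A,B)\quad\Longrightarrow\quad -\|E\|_q\,\Gamma(q,B)\preceq E\preceq\|E\|_q\,\Gamma(q,B).
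\end{equation}

\subsection{Query complexity}

We use the standard query model~\cite{bbcmw}, in which one query can apply the phase $(-1)^{x_i}$ controlled on $i$, or do nothing. If an algorithm is in state $\psi_x$ on input $x$, its \emph{state matrix} is the matrix $M\succeq0$ defined by
\[
\langle\psi_x,\psi_y\rangle=\sum_{U,V}M_{UV}\chi_U(x)\chi_V(y).
\]
All our matrices will be real. Initially $M=e_\emptyset e_\emptyset\tr$.

\begin{lemma}[see \cite{bss}]\label{gram}
If $M=M_0+\sum_{i=1}^nM_i$ with all $M_i\succeq0$, then one query can change $M$ into $M_0+\sum_iZ_{\{i\}}M_iZ_{\{i\}}$. If $M$ commutes with $F$, then $f$ can be computed exactly without further queries.
\end{lemma}

\begin{proof}
Choose vectors $\psi_{x,i}$ that realize $M_i$. The vectors $\sum_i|i\rangle\psi_{x,i}$ have the same inner products as the $\psi_x$, so an input-independent isometry produces them. Now query. If $M$ commutes with $F$, then $\psi_x\perp\psi_y$ whenever $f(x)\ne f(y)$, so a projective measurement reveals $f(x)$.
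\end{proof}

Accordingly, we can split $M$ into positive semidefinite summands and treat them independently. A summand $Y$ can be left alone, or replaced by $Z_KYZ_K$ in the course of $|K|$ queries. Between queries, summands can be merged and split anew.

The next lemma moves a small summand a long way in a single query. Let $\K$ be the family of all sets of size at most $k$, and let
\[
\Av(X)=\frac1{|\K|}\sum_{K\in\K}Z_KXZ_K .
\]

\begin{lemma}\label{belt}
Let $Y_\alpha\succeq0$ and $K_\alpha,K'_\alpha\in\K$, for finitely many $\alpha$. If $M\succeq|\K|\Av(\sum_\alpha Y_\alpha)$, then one query can change $M$ into
\[
M-\sum_\alpha Z_{K_\alpha}Y_\alpha Z_{K_\alpha}+\sum_\alpha Z_{K'_\alpha}Y_\alpha Z_{K'_\alpha}.
\]
\end{lemma}

\begin{proof}
Join $K_\alpha$ to $K'_\alpha$ by a path of distinct sets in $\K$, where consecutive sets differ in one element. For each set $K$ on the path except the last, split off the summand $Z_KY_\alpha Z_K$. The hypothesis says that all these summands fit inside $M$ together. Move each of them one step along its path. The changes telescope.
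\end{proof}

\subsection{Checkpoints}

From now on $n$ is even and sufficiently large. Fix integers
\[
k=n^{0.8}+O(1),\qquad m=n^{0.9}+O(1),\qquad w=n^{0.97}+O(1),\qquad r=n^{0.99}+O(1),
\]
with $k$ odd and $w$ even. Put $\lambda=(1-2/n)^k$, so that $1-\lambda=\Theta(k/n)$, and put
\[
\kappa=e^{-n^{0.88}}.
\]
Let $u_0=n/2-r$ and $u_{j+1}=\lfloor\lambda u_j\rfloor$, and let $J-1$ be the first index with $u_{J-1}=0$. Then $u_J=0$ and $J=O(n^{0.2}\log n)$. The indices $0,\dots,J$ are the \emph{checkpoints}. Write $t_j=n/2-u_j$ and $k_j=t_{j+1}-t_j\le k+1$, and define
\[
A_j=\{U:\bigl||U|-t_j\bigr|\le w\},\qquad B_j=\{S:\delta(S)>u_j+2r\},\qquad \V_j=\V(A_j,B_j).
\]
The space $\V_j$ is our version of~\eqref{twodeg}. The \emph{core} of $A_j$ consists of the sets with $\bigl||U|-t_j\bigr|\le w/2$.

Let $\pi$ be the distribution on $\{-w,\dots,w\}$ with $\pi(v)$ proportional to $\binom n{n/2+v}$. Consecutive values of $\pi$ have ratio $1+O(w/n)$. Define a distribution on $A_j$ by
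\[
\nu_j(U)=\pi(|U|-t_j)\Big/\binom n{|U|},
\]
and let $p_j$ be $\nu_j$ conditioned on the core. We abbreviate $\Gamma_j=\Gamma(\nu_j,B_j)$ and $\|\cdot\|_j=\|\cdot\|_{\nu_j}$. Note that $B_0=\emptyset$, so $\Gamma_0=\diag(\nu_0)$, and that $\nu_J$ is uniform on $A_J$.

Multiplying ratios of consecutive binomial coefficients gives
\begin{equation}\label{binom}
\binom n{t-y}\le e^{-2y(y-1)/n}\binom nt\qquad(0\le y\le t\le n/2).
\end{equation}
In particular, $\nu_j$ has mass $e^{-\Omega(n^{0.94})}$ outside the core.

\subsection{Random functions}

Let $H_j=\binom n{t_j}$. On $A_j$ we have $\nu_j=n^{\pm O(w)}/H_j$, and $|A_j|\le n^{O(w)}H_j$. Call a vector $a$ \emph{flat} at $j$ if
\[
\|a\|_\infty\le n^{O(w)}/H_j\qquad\text{and}\qquad\|a\|_1\le n^{O(w)}.
\]
All implied constants are absolute. Let $B_j^*=\{S:\delta(S)\ge u_j+r\}$. By~\eqref{binom},
\begin{equation}\label{thin}
|B_j^*|\le e^{-\Omega(n^{0.98})}H_j .
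\end{equation}
We write $\eta$ for any quantity bounded by $e^{-\Omega(n^{0.98})}$. Since $w\log n=o(n^{0.98})$, such a quantity absorbs factors $n^{O(w)}$.

\begin{lemma}\label{random}
Fix a list of $2^{O(n)}$ pairs $(j,a)$ with $a$ flat at $j$. For almost all $f$, every pair on the list and all $B,B'\subseteq B_j^*$ satisfy
\[
\Bigl\|\,C_B\tr\diag(a)\,C_{B'}-\Bigl(\sum_Ua(U)\Bigr)I_{B,B'}\Bigr\|\le\eta ,
\]
where the $(S,S')$-entry of $I_{B,B'}$ is $1$ if $S=S'$ and $0$ otherwise.
\end{lemma}

The proof is in the appendix. This is the only place where the upper bound uses randomness of~$f$. Every vector to which we apply the lemma is independent of $f$ and is specified by a bounded number of subsets of $[n]$ and integers up to $n$, so there are $2^{O(n)}$ of them. We fix an $f$ for which the conclusion holds for all these vectors.

\section{An approximate algorithm}\label{secapprox}

\subsection{Cutting out the forbidden directions}

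We first show that $\Gamma(q,B)$ is close to a simple expression that is quadratic in the Fourier coefficients of $(-1)^f$.

\begin{lemma}\label{short}
Let $q$ be a distribution on a subset of $A_j$ that is flat at $j$ and has mass $e^{-\Omega(n^{0.94})}$ outside the core. Let $p$ be $q$ conditioned on the core, and let $B\subseteq B_j^*$. Then
\[
\Bigl\|\,\Gamma(q,B)-\diag(q)+\sum_{S\in B}G_S\,pp\tr G_S\Bigr\|_q\le e^{-\Omega(n^{0.94})}.
\]
\end{lemma}

\begin{proof}
Work on the support of $q$, and put $W=\diag(\sqrt q)\,C_B$ and $W'=\diag(p/\sqrt q)\,C_B$. The projector in the definition of $\Gamma(q,B)$ is the identity minus the projector onto the column space of $W$. By Lemma~\ref{random}, $\|W\tr W-I\|\le\eta$, so the latter projector is within $\eta$ of $WW\tr$. The same lemma gives
\[
\|W-W'\|^2\le\sum_U\frac{(q(U)-p(U))^2}{q(U)}+\eta\le e^{-\Omega(n^{0.94})}.
\]
Finally, $\diag(\sqrt q)\,W'W'^{\mathsf T}\diag(\sqrt q)=\sum_{S\in B}G_Spp\tr G_S$.
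\end{proof}

In such expressions, the terms for different $S$ are nearly orthogonal.

\begin{lemma}\label{norm}
Let $b_\beta$ be $n^{O(w)}$ vectors that are flat at $j$ and supported on $A_j$. For $S\in B_j^*$, let $h^S=\sum_\beta c^S_\beta b_\beta b_\beta\tr$ with $0\le c^S_\beta\le1$. Then $\|\sum_SG_Sh^SG_S\|_j\le\max_S\|h^S\|_j+\eta$.
\end{lemma}

\begin{proof}
The left-hand side is the norm of the Gram matrix of the vectors $(c^S_\beta)^{1/2}\diag(\nu_j)^{-1/2}G_Sb_\beta$. Up to the coefficients $c$, the $(\beta,\beta')$-block of this matrix is $C_{B_j^*}\tr\diag(b_\beta b_{\beta'}/\nu_j)C_{B_j^*}$, where the product and quotient are entrywise. Replace every block by the scalar matrix given by Lemma~\ref{random}. This changes the norm by at most $n^{O(w)}\eta$, which is again of the form $\eta$. What remains is a direct sum over $S$ of Gram matrices of norm $\|h^S\|_j$.
\end{proof}

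\subsection{Rerouting the pieces}

The next lemma disposes of a piece that has been cut out. It pushes each $S$ towards the middle level, where there are many more sets, so the piece gets diluted.

\begin{lemma}\label{dilute}
Let $j,j'$ be checkpoints and $\ell$ an integer with $m\le\ell\le2m$, $|u_j-u_{j'}|\le2m$, and $u_{j'}\ge u_j-\ell$. Let $a_\alpha$ be $n^{O(k)}$ vectors that are flat at $j$ and supported on the core of $A_j$. Let $h^S=\sum_\alpha c^S_\alpha a_\alpha a_\alpha\tr$ with $0\le c^S_\alpha\le1$. Suppose that
\begin{enumerate}
\item $h^S\preceq\diag(p_j)$ for all $S$;
\item $c^S_\alpha=0$ unless $\delta(S)\ge u_j+3r/2$;
\item if $S\in B_j$ and $c^S_\alpha\ne0$, then the entries of $a_\alpha$ sum to $0$.
\end{enumerate}
Then there are matrices $Y_L\succeq0$, indexed by the sets $L$ of size $\ell$, such that $Y_L$ lives on $\V_j$, $Z_LY_LZ_L$ lives on $\V_{j'}$, and
\[
\Bigl\|\sum_LY_L-\sum_SG_Sh^SG_S\Bigr\|_j\le\eta,\qquad
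\Bigl\|\sum_LZ_LY_LZ_L\Bigr\|_{j'}\le e^{-\Omega(n^{0.89})}.
\]
\end{lemma}

\begin{proof}
Call $L$ \emph{inward} for $S$ if $\delta(S\oplus L)=\delta(S)-\ell$. A set $S$ as in condition~2 has $\binom{n/2+\delta(S)}\ell$ inward sets. Let $c^S_{\alpha,L}$ be $c^S_\alpha$ divided by this number if $L$ is inward for $S$, and $0$ otherwise. Let $W_{\alpha,L}$ have columns $(c^S_{\alpha,L})^{1/2}G_Sa_\alpha$ for $S\in B_j^*$, and put $Y_L^0=\sum_\alpha W_{\alpha,L}W_{\alpha,L}\tr$. Then $\sum_LY_L^0=\sum_SG_Sh^SG_S$.

\emph{Meeting the constraints.} Let $B_L=B_j\cup(B_{j'}\oplus L)$, which is contained in $B_j^*$. If $S\notin B_j$ and $c^S_{\alpha,L}\neq0$, then $\delta(S\oplus L)\le u_j+2r-\ell\le u_{j'}+2r$, so $S\notin B_L$. Hence $a_\alpha$ sums to $0$ whenever $S\in B_L$ and $c^S_{\alpha,L}\ne0$, and Lemma~\ref{random} gives
\[
\|C_{B_L}\tr W_{\alpha,L}\|\le\eta .
\]
Let $A$ be the core of $A_j$. Applied to $1_A/|A|$, the same lemma shows that all singular values of $\diag(1_A)C_{B_L}$ are at least $\sqrt{H_j/2}$. Applied to $H_ja_\alpha^2$, it gives $\|W_{\alpha,L}\|\le n^{O(w)}/\sqrt{H_j}$.

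Now project the columns of each $W_{\alpha,L}$ orthogonally onto $\V(A,B_L)$. This changes $W_{\alpha,L}$ by at most $\eta/\sqrt{H_j}$. Define $Y_L$ like $Y^0_L$, but from the projected matrices. Then $\|Y_L-Y_L^0\|\le\eta/H_j$. Since $w/2+4m\le w$, we have $A\oplus L\subseteq A_{j'}$, so $Y_L$ and $Z_LY_LZ_L$ live on the required spaces. There are $n^{O(m)}$ sets $L$, so replacing $Y_L$ by $Y_L^0$ changes both norms in the statement by at most $\eta$. This proves the first bound.

\emph{Dilution.} We have $\sum_LZ_LY_L^0Z_L=\sum_SG_S\tilde h^SG_S$, where
\[
\tilde h^S=\binom{n/2+\delta(S)+\ell}\ell^{-1}\sum_{L\text{ inward for }S\oplus L}Z_Lh^{S\oplus L}Z_L .
\]
Only sets with $\delta(S)\ge u_j+3r/2-2m$ occur, and these belong to both $B_j^*$ and $B^*_{j'}$. For such $S$ the sum has $\binom{n/2-\delta(S)}\ell$ terms, and we may assume this number is positive. Put $\omega(y)=(n/2+y)/(n/2-y)$. The ratio of the two binomial coefficients is at most $\omega(u_j+r)^{-\ell}$.

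Suppose $U\oplus L$ is in the core of $A_j$. The levels of $U$ and $U\oplus L$ differ by at most $\ell$, and both are within $u_j+w$ of $n/2$. The arguments of $\pi$ in $\nu_j(U\oplus L)$ and $\nu_{j'}(U)$ differ by at most $4m$. Therefore
\[
p_j(U\oplus L)\le2\nu_j(U\oplus L)\le2e^{O(mw/n)}\,\omega(u_j+w)^\ell\,\nu_{j'}(U).
\]
The derivative of $\ln\omega$ is at least $4/n$, so condition~1 gives
\[
\|\tilde h^S\|_{j'}\le2\exp\bigl(O(mw/n)-4m(r-w)/n\bigr)=e^{-\Omega(n^{0.89})}.
\]
Lemma~\ref{norm}, applied at $j'$ to the vectors $Z_La_\alpha$, proves the second bound.
\end{proof}

\subsection{Reaching the middle level}

We allow $d_j$ queries between checkpoints $j$ and $j+1$, where $d_j=k_j$ for $j<J-1$ and $d_{J-1}=m$. A \emph{move} from $j$ to $j'>j$ is a pair $(Y,K)$ such that $Y\succeq0$ lives on $\V_j$, $Z_KYZ_K$ lives on $\V_{j'}$, and $|K|\le d_j+\dots+d_{j'-1}$. Given a family of moves, let $\Out_j$ be the sum of $Y$ over the moves leaving~$j$, and let $\In_j$ be the sum of $Z_KYZ_K$ over the moves entering~$j$. By convention, $\In_0=\Gamma_0$ and $\Out_J=\Gamma_J$.

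\begin{proposition}\label{flow}
There is a finite family of moves such that, for every $j$, both $\In_j$ and $\Out_j$ lie between $(1-\kappa)\Gamma_j$ and $(1+\kappa)\Gamma_j$.
\end{proposition}

\begin{proof}
From $J-1$ to $J$ we use the move $(\Gamma_{J-1},\emptyset)$; note that $\Gamma_{J-1}=\Gamma_J$. Now let $j<J-1$.

\emph{Main moves.} Let $K$ be a uniformly random set of size $k_j$. For $U\in A_j$ disjoint from $K$, put $q_K(U)=\pi(|U|-t_j)/\binom{n-k_j}{|U|}$, and put $q_K(U)=0$ otherwise. Let $p_K$ be $q_K$ conditioned on the core. These distributions are flat, and by symmetry
\[
\E_K\,q_K=\nu_j,\qquad \E_K\,p_K=p_j,\qquad \E_K\,Z_Kq_K=\nu_{j+1},\qquad \E_K\,Z_Kp_K=p_{j+1}.
\]
The family $B_K=B_{j+1}\oplus K$ contains $B_j$, and its members have $\delta(S)\ge u_j+3r/2$. Hence the pairs
\[
\Bigl(\tbinom n{k_j}^{-1}\Gamma(q_K,B_K),\;K\Bigr)
\]
are moves from $j$ to $j+1$.

\emph{The surplus at $j$.} Apply Lemma~\ref{short} to $\nu_j$ and to each $q_K$, and average. Up to $e^{-\Omega(n^{0.94})}$ in the norm $\|\cdot\|_j$, the difference $\Gamma_j-\E_K\Gamma(q_K,B_K)$ equals $\sum_SG_Sh^SG_S$, where
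\[
h^S=\begin{cases}\E_K\,(p_K-p_j)(p_K-p_j)\tr&\text{if }S\in B_j,\\[2pt] \E_K\,1[S\in B_K]\,p_Kp_K\tr&\text{if }S\notin B_j.\end{cases}
\]
In both cases $h^S\preceq\E_K\,p_Kp_K\tr\preceq\E_K\diag(p_K)=\diag(p_j)$, so the three conditions of Lemma~\ref{dilute} hold. Let $j'$ be the first checkpoint with $t_{j'}\ge t_j+m$, and let $\ell=t_{j'}-t_j$. If there is no such checkpoint, take $j'=J$ and $\ell=m$. We add the pairs $(Y_L,L)$ given by the lemma as moves from $j$ to~$j'$.

\emph{The deficit at $j+1$.} Conjugate the estimate for $q_K$ by $Z_K$ before averaging, and use Lemma~\ref{short} for $\nu_{j+1}$. Up to $e^{-\Omega(n^{0.94})}$ in the norm $\|\cdot\|_{j+1}$, the difference $\Gamma_{j+1}-\E_KZ_K\Gamma(q_K,B_K)Z_K$ equals $\sum_{S\in B_{j+1}}G_ShG_S$, where
\[
h=\E_K\,(Z_Kp_K-p_{j+1})(Z_Kp_K-p_{j+1})\tr\preceq\diag(p_{j+1}).
\]
If $B_{j+1}$ is empty there is nothing to do. Otherwise $t_{j+1}>2r$, while $t_0=r$, so there is a last checkpoint $j'$ with $t_{j'}\le t_{j+1}-m$. Apply Lemma~\ref{dilute} to $j+1$ and $j'$ with $\ell=m$, and use the result backwards in time: we add the pairs $(Z_LY_LZ_L,L)$ as moves from $j'$ to $j+1$.

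The added moves make up every surplus and deficit, up to $e^{-\Omega(n^{0.94})}$. Their diluted ends contribute at most $2J\,e^{-\Omega(n^{0.89})}$ at any checkpoint. Hence $\|\In_j-\Gamma_j\|_j$ and $\|\Out_j-\Gamma_j\|_j$ are at most $\kappa$. These differences live on $\V_j$, so~\eqref{order} finishes the proof.
\end{proof}

\subsection{Making the space symmetric}

For $w\le b\le2r$, let $A^b=\{U:\delta(U)\le b\}$ and $\V^b=\V(A^b,B_J)$, and let $\Pi^b$ be the orthogonal projector onto $\V^b$. Then $\Gamma_J=\Pi^w/|A_J|$. Since $B_J$ is the complement of $A^{2r}$, the space
\[
\V^{2r}=\operatorname{span}(A^{2r})\cap F\operatorname{span}(A^{2r})
\]
is invariant under $F$. It is spanned by polynomials that vanish on $f^{-1}(0)$ or on $f^{-1}(1)$, and $\Pi^{2r}$ commutes with~$F$. We go from $\Pi^w$ to $\Pi^{2r}$ one level at a time. Write $Z_0=I$ and $Z_i=Z_{\{i\}}$.

\begin{lemma}\label{widen}
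For $w\le b<2r$ there are $Y_0,\dots,Y_n\succeq0$ living on $\V^b$, with each $Z_iY_iZ_i$ living on $\V^{b+1}$, such that $\|\sum_iY_i-\Pi^b\|\le\kappa$ and $\|\sum_iZ_iY_iZ_i-\Pi^{b+1}\|\le\kappa$.
\end{lemma}

\begin{proof}
In this proof, \emph{small} means $e^{-\Omega(n^{0.94})}$. For $U\in A^b$ let $\varphi(U)=\binom n{n/2+b+1}/\binom n{|U|}$, doubled on the middle level, and let $\varphi=0$ elsewhere. Then $0\le\varphi\le1$. By~\eqref{binom}, the average of $\varphi$ is small, and so are its values on the middle level. Send the mass of each $U$ in equal parts to its neighbors with larger $\delta$, and let $\varphi_i$ be the part that is sent by flipping $i$. With $O=A^{b+1}\setminus A^b$, we have
\[
\sum_i\varphi_i=\varphi,\qquad \sum_iZ_i\varphi_i=\varphi+1_O-\varphi\cdot1[\delta=0].
\]

Let $P=\diag(1_{A^b})$ and $B\subseteq B_J^*$. By Lemma~\ref{random}, the projector onto $\V(A^b,B)$ is within $\eta$ of $P-PC_BC_B\tr P/|A^b|$. Also $\|\diag(\sqrt\psi)\,C_B\|^2/N$ is small when $\psi$ is one of $\varphi$, $\varphi_i$, $1_O$. This has two consequences. Compressing $\diag(\varphi)$ or $\diag(\varphi_i)$ to $\V(A^b,B)$ changes it by a small amount, and $\Pi^{b+1}-\Pi^b-\diag(1_O)$ has small norm.

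Let $Y_0=\Pi^b(I-\diag(\varphi))\Pi^b$. For $i\ge1$, let $Y_i$ be the compression of $\diag(\varphi_i)$ to the space $\V(A^b,B_J\cup(B_J\oplus\{i\}))$. These matrices live on the required spaces. Up to small errors, $\sum_iY_i$ is $\Pi^b$ and $\sum_iZ_iY_iZ_i$ is $\Pi^b+\diag(1_O)$.
\end{proof}

\section{The exact algorithm}\label{secexact}

If we scale the moves of section~\ref{secapprox} down slightly, they fit inside the available state matrix, but they leave a remainder at each checkpoint. We have no control over the structure of this remainder. We therefore move it by random shifts, which work for any matrix. These shifts are too slow to keep up with the main moves, and Lemma~\ref{belt} makes up for that.

\subsection{Random shifts}

In this section, $K$ is the symmetric difference of $k$ independent uniformly random singletons, so $K\in\K$. For every $U$, the mean of $|U\oplus K|-n/2$ is $\lambda(|U|-n/2)$. Changing one singleton changes $|U\oplus K|$ by at most~$2$. By the bounded differences inequality, $|U\oplus K|$ is within $\sqrt n$ of its mean except with probability
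\[
\theta=2e^{-n/(2k)}=e^{-\Omega(n^{0.2})}.
\]

\begin{lemma}\label{typical}
Let $\nu$ be a distribution with support $A$ that is flat at $j$, and let $D=\diag(\nu)$. Let $A_K\subseteq A$ and $B\subseteq B_K\subseteq B_j^*$ be families that do not depend on $f$. Suppose $\Pr[U\notin A_K]\le\theta$ for every $U\in A$, and $\Pr[S\in B_K]\le\theta$ for every $S\notin B$. Let $\Pi$ and $Q_K$ be the orthogonal projectors onto $D^{-1/2}\V(A,B)$ and $D^{-1/2}\V(A_K,B_K)$. Then $Q_K\preceq\Pi$ and $\|\E_K(\Pi-Q_K)\|\le30\theta$.
\end{lemma}

\begin{proof}
The first claim is clear. Let $z$ be a unit vector in the range of $\Pi$. We bound $\E\|z-Q_Kz\|^2$.

Put $P_K=\diag(1_{A_K})$ and $W_K=P_KD^{1/2}C_{B_K}$. Then $Q_K$ is $P_K$ minus the projector onto the column space of $W_K$. By Markov's inequality, $\nu(A_K)\ge1/2$ except with probability $2\theta$. In that case Lemma~\ref{random} gives $W_K\tr W_K\succeq I/3$, and hence
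\[
\|z-Q_Kz\|^2\le\|z-P_Kz\|^2+3\|W_K\tr z\|^2 .
\]
We have $\E\|z-P_Kz\|^2\le\theta$. Lemma~\ref{random} also gives $\|D^{1/2}C_{B_j^*}\|^2\le2$. So the vector $y=C_{B_j^*}\tr D^{1/2}z$ has $\|y\|^2\le2$, and it vanishes on $B$. Consequently
\[
\E\|W_K\tr z\|^2\le2\,\E\sum_{S\in B_K}y(S)^2+4\,\E\|z-P_Kz\|^2\le8\theta .
\]
Altogether $\E\|z-Q_Kz\|^2\le2\theta+\theta+24\theta$.
\end{proof}

\subsection{Carrying the remainder}

Let $\Lambda=n2^{\sqrt n+2}$. The next lemma moves a remainder to the next checkpoint, while its relative size grows by at most this factor.

\begin{lemma}\label{carry}
Let $j<J$, and suppose $0.9\,\epsilon\,\Gamma_j\preceq Y\preceq1.1\,\epsilon\,\Gamma_j$. Then $Y=\sum_{K\in\K}Y_K$ for some $Y_K\succeq0$ with
\[
\sum_KZ_KY_KZ_K\preceq\Lambda\,\epsilon\,\Gamma_{j+1}.
\]
\end{lemma}

\begin{proof}
For $U\in A_j$ write $v=|U|-t_j$ and $v'=|U\oplus K|-t_{j+1}$. The mean of $v'$ is within $1$ of $\lambda v$. Let
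\[
A_K=\{U\in A_j:|v'-\lambda v|\le\sqrt n+1\},\qquad B_K=B_j\cup(B_{j+1}\oplus K).
\]
Since $\lambda w+\sqrt n+1\le w$, we have $A_K\oplus K\subseteq A_{j+1}$. Since $\lambda(u_j+2r)+\sqrt n\le u_{j+1}+2r$, each $S\notin B_j$ is in $B_K$ with probability at most $\theta$. So Lemma~\ref{typical} applies with $\nu=\nu_j$ and $B=B_j$. We use its notation, and put $R_K=\Pi-Q_K$.

On symmetric matrices living on the range of $\Pi$, consider the linear map $\mathcal A(X)=\E\,Q_KXQ_K$. We have
\[
X-\mathcal A(X)=(\E R_K)X+X(\E R_K)-\E\,R_KXR_K ,
\]
and the right-hand side has norm at most $90\theta\|X\|$. Hence $\mathcal A$ is invertible, and $X=\mathcal A^{-1}(D^{-1/2}YD^{-1/2})$ satisfies $0\preceq X\preceq2\epsilon\Pi$. Define
\[
Y_K=\Pr[K]\,D^{1/2}Q_KXQ_KD^{1/2}.
\]
These matrices sum to $Y$, each $Z_KY_KZ_K$ lives on $\V_{j+1}$, and
\[
\sum_KZ_KY_KZ_K\preceq2\epsilon\diag(\mu),\qquad\text{where }\mu=\E\,Z_K(\nu_j1_{A_K}).
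\]
The vector $\mu$ is constant on each level. Its total mass on level $t_{j+1}+v'$ is at most the sum of $\pi(v)$ over those $v$ with $|v'|\le|v|+\sqrt n+1$. Now $\pi$ decreases in $|v|$, and consecutive values have ratio at most~$2$. So each of these terms is at most $2^{\sqrt n+1}\pi(v')$. Hence $2\mu\le\Lambda\nu_{j+1}$, and~\eqref{order} applies.
\end{proof}

\subsection{Canceling the remainder}

\begin{lemma}\label{cancel}
Let $Y\succeq0$ live on $\V^{2r}$. There are $Y_K\succeq0$, for $K\in\K$, such that $\sum_KY_K\preceq2n^3\|Y\|\,\Pi^{2r}$ and the matrix $Y+\sum_K(Z_KY_KZ_K-Y_K)$ commutes with $F$.
\end{lemma}

\begin{proof}
Write $\Pi=\Pi^{2r}$, and let $Q_K$ be the orthogonal projector onto
\[
\V^{2r}\cap Z_K\V^{2r}=\V\bigl(A^{2r}\cap(A^{2r}\oplus K),\;B_J\cup(B_J\oplus K)\bigr).
\]
It commutes with $F$ and with $Z_K$. Since $2\lambda r+\sqrt n\le2r$, Lemma~\ref{typical} applies to the uniform distribution on $A^{2r}$, and gives $\|\E(\Pi-Q_K)\|\le30\theta$. For symmetric $X$, define
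\[
\mathcal N(X)=\E\,Z_KXZ_K,\qquad \Phi(X)=\E\,Q_K(X-Z_KXZ_K)Q_K .
\]
By Cauchy--Schwarz, $\|\E(\Pi-Q_K)M_K\|\le\sqrt{30\theta}\max_K\|M_K\|$ for any matrices $M_K$. Therefore
\begin{equation}\label{phi}
\|\Phi(X)-\Pi(X-\mathcal N(X))\Pi\|=O(\sqrt\theta)\,\|X\| .
\end{equation}

Let $\mathcal E$ be the space of symmetric matrices that live on $\V^{2r}$ and anticommute with~$F$. Change to the basis indexed by inputs $x$, in which $F$ is diagonal. There every $E\in\mathcal E$ has zero diagonal, and $\mathcal N$ multiplies the $(x,y)$-entry by $(1-2|x\oplus y|/n)^k$. Because $k$ is odd, the map $\mathcal L=(\mathrm{id}+\mathcal N)/2$ multiplies each off-diagonal entry by a number in $[0,1-1/n]$. Passing through the Frobenius norm, we get $\|\mathcal L^{n^3}(E)\|\le e^{-n^2}\sqrt N\,\|E\|$. Put
\[
\Psi(E)=\frac12\sum_{s<n^3}\mathcal L^s(E).
\]
Then $\|\Psi(E)\|\le n^3\|E\|/2$ and $\Psi(E)-\mathcal N(\Psi(E))=E-\mathcal L^{n^3}(E)$. The map $\Phi\Psi$ sends $\mathcal E$ to itself, and by~\eqref{phi} it satisfies $\|\Phi\Psi(E)-E\|\le\|E\|/2$. So it is invertible on $\mathcal E$, and its inverse has norm at most~$2$.

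Apply this to $E=(Y-FYF)/2$. We obtain a symmetric $X$ with $\Phi(X)=E$ and $\|X\|\le n^3\|Y\|$. Since $\Phi(I)=0$, we may add $\|X\|I$ to $X$, so that $0\preceq X\preceq2n^3\|Y\|I$. Take $Y_K=\Pr[K]\,Q_KXQ_K$. Then
\[
Y+\sum_K(Z_KY_KZ_K-Y_K)=Y-\Phi(X)=\tfrac12(Y+FYF),
\]
which commutes with $F$.
\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{Upper bound.} If $n$ is odd, we first query one variable. Both restrictions of $f$ are uniformly random, so we may assume that $n$ is even. Put $\epsilon_j=(100\Lambda)^{j+1}\kappa$ for $j\ge-1$. Since $(100\Lambda)^{J+1}=e^{O(n^{0.7}\log n)}$ and $|\K|=e^{O(n^{0.8}\log n)}$, we have
\begin{equation}\label{tiny}
|\K|\,\epsilon_J=e^{-\Omega(n^{0.88})}.
\end{equation}
The algorithm has four phases.

\smallskip
\emph{Phase 1.} Split the initial state matrix into multiples of itself, with weights $\nu_0(U)/|\K|$, and shift the corresponding part by $U\oplus K$, for $U\in A_0$ and $K\in\K$. This takes $t_0+w+k$ queries and gives the state matrix $\Av(\Gamma_0)$.

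\smallskip
\emph{Phase 2.} Take the moves of Proposition~\ref{flow}. For each move $(Y,K)$ that leaves checkpoint $j$, we will split off the summand $(1-\epsilon_j)\Av(Y)$ and shift it by $K$. It arrives in time as $(1-\epsilon_j)\Av(Z_KYZ_K)$. We claim that when we reach checkpoint $j$, the part of the state matrix that is not on its way to a later checkpoint is
\[
\Av(\In'_j)+Y_j,\qquad\text{with }0\preceq Y_j\preceq\Lambda\epsilon_{j-1}\Gamma_j .
\]
Here $\In'_j$ is $\In_j$ with each move scaled by its factor. The claim holds for $j=0$, with $\In'_0=\Gamma_0$ and $Y_0=0$.

Suppose it holds for $j$. All scaling factors so far lie in $[1-\epsilon_{j-1},1]$, so the remainder $R_j=\In'_j-(1-\epsilon_j)\Out_j$ satisfies
\[
(\epsilon_j-\epsilon_{j-1}-2\kappa)\Gamma_j\preceq R_j\preceq(\epsilon_j+2\kappa)\Gamma_j .
\]
Hence $R_j\succeq0$, and $R_j+Y_j$ lies between $0.9\epsilon_j\Gamma_j$ and $1.1\epsilon_j\Gamma_j$. If $j<J$, we make two extra queries using Lemma~\ref{belt}:
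\begin{enumerate}
\item Move the summand $Z_KR_jZ_K/|\K|$ to $R_j/|\K|$, for each $K\in\K$. This replaces $\Av(R_j)$ by $R_j$.
\item Split $R_j+Y_j$ as in Lemma~\ref{carry}, and shift each part by its set $K$. The result is $Y_{j+1}$.
\end{enumerate}
The hypothesis of Lemma~\ref{belt} holds both times by~\eqref{tiny}, because the summand $(1-\epsilon_j)\Av(\Out_j)\succeq\frac12\Av(\Gamma_j)$ is present. We then start the moves that leave $j$ and make $d_j$ queries. This proves the claim for $j+1$.

At checkpoint $J$ all moves have arrived, and the state matrix is $\Av((1-\epsilon_J)\Gamma_J+R_J)+Y_J$. This phase takes $n/2-t_0+m+2J$ queries.

\smallskip
\emph{Phase 3.} For $b=w,\dots,2r$ we maintain a state matrix of the form
\[
\bigl(\Av(\alpha\Pi^b+R)+Y\bigr)\big/|A_J|,
\]
where $\alpha\le1$ and $R,Y\succeq0$ live on $\V^b$. Phase~2 gives this for $b=w$, with $\alpha=1-\epsilon_J$ and $\|R\|,\|Y\|\le2\epsilon_J$. To go from $b$ to $b+1$, scale the matrices of Lemma~\ref{widen} by $\alpha/(1+\kappa)$, so that their sum fits inside $\alpha\Pi^b$. Apply $\Av$ to each of them and make one query. The result has the same form, with $\alpha$ multiplied by $(1-\kappa)/(1+\kappa)$ and $\|R\|$ increased by at most $4\kappa$. After $2r-w$ queries we have $b=2r$, $\alpha\ge1/2$, and $|\K|(\|R\|+\|Y\|)=e^{-\Omega(n^{0.88})}$.

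\smallskip
\emph{Phase 4.} Use Lemma~\ref{belt} once to replace $\Av(R)$ by $R$. Use it once more to shift the matrices that Lemma~\ref{cancel} gives for $R+Y$. Its hypothesis holds both times because of the summand $\alpha\Av(\Pi^{2r})$. That summand commutes with $F$, and now the rest of the state matrix does too. By Lemma~\ref{gram}, we can output $f(x)$ with certainty.

The total number of queries is $n/2+2r+k+m+2J+2=n/2+O(n^{0.99})$.

\medskip
\emph{Lower bound.} The top Fourier coefficient of $(-1)^f$ is proportional to a sum of $N$ independent uniform signs, so it vanishes with probability $O(N^{-1/2})$. Hence almost all $f$ have degree $n$, and $Q_E(f)\ge\deg(f)/2$ by~\cite{bbcmw}.
\end{proof}

\subsection{Relation to other complexity measures}

\begin{corollary}
For almost all $f$, each of $Q_E(f)$, $Q_2(f)$, $\NQ(f)$, and $\NQ(1-f)$ equals $(1/2+o(1))\,n$.
\end{corollary}

\begin{proof}
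All four are at most $Q_E(f)$, and the lower bound on $Q_2(f)$ is the result of~\cite{absw}. For $\NQ(f)=\ndeg(f)$ we may assume that $n$ is even, by restricting one variable. Suppose a nonzero polynomial of degree at most $n/2-r$ vanishes on $f^{-1}(0)$ or on $f^{-1}(1)$. Then it is an eigenvector of $F$ with eigenvalue $\pm1$, supported on $B=B_J^*$. However, by Lemma~\ref{random}, the $B\times B$ submatrix of $F$ has squared norm
\[
\|C_B\tr\diag(1_B/N)\,C_B\|\le|B|/N+\eta<1,
\]
which is a contradiction.
\end{proof}

Thus, for a typical function, asking for certainty costs asymptotically no more than asking for a positive acceptance probability. This is far from true for every function: $\NQ(\mathrm{OR})=1$, whereas $Q_E(\mathrm{OR})=n$.

\section{Future work}

The main remaining question is the second-order term. With bounded error, $n/2+O(\sqrt n)$ queries suffice. We expect that $n/2+\sqrt n\,(\log n)^{O(1)}$ queries suffice for exact computation of almost all functions, but our proof needs four widely separated scales $k,m,w,r$ and does not give this.

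One can also consider random functions with only $2^{\beta n}$ ones, for a constant $\beta<1$. The lower bound
\[
Q_E(f)\ge\max\{\ndeg(f),\ndeg(1-f)\}
\]
of~\cite{wolf} holds for all functions, and we have shown that it is asymptotically tight for uniformly random ones. We do not know whether it remains tight at every density.

\appendix
\section{Proof of Lemma~\ref{random}}

We use the following inequality. It combines decoupling with the noncommutative Khintchine inequality for Rademacher chaos of order two~\cite{hp}; see~\cite[section~6]{rauhut}.

\begin{quote}
Let $M_{xy}$ be real $d\times d$ matrices, where $x$ and $y$ range over a set of size $N$, with $M_{xx}=0$. Let $\xi_x$ be independent uniform signs. Let $\sigma$ be the largest of
\[
\Bigl\|\sum_{x,y}M_{xy}M_{xy}\tr\Bigr\|^{1/2},\quad\Bigl\|\sum_{x,y}M_{xy}\tr M_{xy}\Bigr\|^{1/2},\quad\bigl\|(M_{xy})_{x,y}\bigr\|,\quad\bigl\|(M_{xy}\tr)_{x,y}\bigr\|,
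\]
where the last two are norms of block matrices. There is an absolute constant $c$ such that, for every integer $s\ge1$,
\[
\Bigl(\E\Bigl\|\sum_{x,y}\xi_x\xi_yM_{xy}\Bigr\|^{2s}\Bigr)^{1/2s}\le c\,s\,(Nd)^{1/2s}\sigma .
\]
\end{quote}

It suffices to treat $B=B'=B_j^*$, since the other cases are submatrices. Let $\xi_x=(-1)^{f(x)}$ and $b_x=(\chi_S(x))_{S\in B}$. Let $\bar a$ be the average entry of $a$, and put
\[
T_{xy}=\frac1N\sum_U(a(U)-\bar a)\,\chi_U(x)\chi_U(y).
\]
Then $T_{xx}=0$, $\|T\|\le2\|a\|_\infty$, and every row and column of $T$ has squared length at most $\|a\|_2^2/N$. We have $g_S(U)=N^{-1/2}\sum_x\xi_x\chi_U(x)\chi_S(x)$ and $\sum_xb_xb_x\tr=NI$. Expanding gives
\[
C_B\tr\diag(a)\,C_B-\Bigl(\sum_Ua(U)\Bigr)I=\sum_{x,y}\xi_x\xi_yM_{xy},\qquad M_{xy}=T_{xy}\,b_xb_y\tr .
\]

Now
\[
\sum_{x,y}M_{xy}M_{xy}\tr=|B|\sum_{x,y}T_{xy}^2\,b_xb_x\tr\preceq|B|\,\|a\|_2^2\,I,
\]
and the same bound holds for $\sum M_{xy}\tr M_{xy}$. After reordering, each of the two block matrices is a $|B|\times|B|$ array of copies of $T$ whose rows and columns have been multiplied by signs. So each has norm at most $2|B|\,\|a\|_\infty$. By flatness and~\eqref{thin},
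\[
\sigma\le\sqrt{|B|\,\|a\|_\infty\|a\|_1}+2|B|\,\|a\|_\infty\le\eta .
\]
Take $s=n^2$. By Markov's inequality, the norm of the sum is $O(n^2\sigma)\le\eta$ except with probability $e^{-2n^2}$. A union bound over the $2^{O(n)}$ pairs completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{amb99} A.~Ambainis, \emph{A note on quantum black-box complexity of almost all Boolean functions}, Inform. Process. Lett., 71 (1999), pp.~5--7.

\bibitem{amb16} A.~Ambainis, \emph{Superlinear advantage for exact quantum algorithms}, SIAM J. Comput., 45 (2016), pp.~617--631.

\bibitem{ambicm} A.~Ambainis, \emph{Understanding quantum algorithms via query complexity}, in Proceedings of the International Congress of Mathematicians, 2018.

\bibitem{absw} A.~Ambainis, A.~Ba\v{c}kurs, J.~Smotrovs, and R.~de Wolf, \emph{Optimal quantum query bounds for almost all Boolean functions}, in Proceedings of the 30th STACS, 2013, pp.~446--453.

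\bibitem{agz} A.~Ambainis, J.~Gruska, and S.~Zheng, \emph{Exact quantum algorithms have advantage for almost all Boolean functions}, Quantum Inf. Comput., 15 (2015), pp.~435--452.

\bibitem{anderson} W.~N.~Anderson, Jr., \emph{Shorted operators}, SIAM J. Appl. Math., 20 (1971), pp.~520--525.

\bibitem{bss} H.~Barnum, M.~Saks, and M.~Szegedy, \emph{Quantum query complexity and semi-definite programming}, in Proceedings of the 18th IEEE Conference on Computational Complexity, 2003, pp.~179--193.

\bibitem{bbcmw} R.~Beals, H.~Buhrman, R.~Cleve, M.~Mosca, and R.~de Wolf, \emph{Quantum lower bounds by polynomials}, J. ACM, 48 (2001), pp.~778--797.

\bibitem{by} A.~Belovs and D.~Yolcu, \emph{One-way ticket to Las Vegas and the quantum adversary}, arXiv:2301.02003, 2023.

\bibitem{vandam} W.~van Dam, \emph{Quantum oracle interrogation: Getting all information for almost half the price}, in Proceedings of the 39th IEEE FOCS, 1998, pp.~362--367.

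\bibitem{hp} U.~Haagerup and G.~Pisier, \emph{Bounded linear operators between $C^*$-algebras}, Duke Math. J., 71 (1993), pp.~889--925.

\bibitem{mjm} A.~Montanaro, R.~Jozsa, and G.~Mitchison, \emph{On exact quantum query complexity}, Algorithmica, 71 (2015), pp.~775--796.

\bibitem{rauhut} H.~Rauhut, \emph{Compressive sensing and structured random matrices}, in Theoretical Foundations and Numerical Methods for Sparse Recovery, de Gruyter, 2010, pp.~1--92.

\bibitem{wolf} R.~de Wolf, \emph{Nondeterministic quantum query and communication complexities}, SIAM J. Comput., 32 (2003), pp.~681--699.

\end{thebibliography}

\end{document}
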